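\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{theoA}{Theorem~A}
\newtheorem*{theoB}{Theorem~B}
\newtheorem*{corA}{Corollary~A}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ran}{ran}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\HH{{\mathcal H}}
\def\Sl{{\mathcal S}}
\def\Rem{{\mathcal R}}
\def\Good{{\mathcal G}}
\def\HS{{\rm HS}}
\def\eps{\varepsilon}
\def\bv{{\bf v}}
\def\bc{{\bf c}}
\def\br{{\bf r}}
\def\bn{{\bf n}}
\def\bS{{\bf S}}

\begin{document}

\title{The smallest singular value, and local eigenvalue statistics,
of random regular digraphs of fixed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be the adjacency matrix of a uniformly random $d$-regular digraph on $n$ vertices, where $d\ge3$ is fixed.
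We prove that its smallest singular value $s_n$ is of order $1/n$ and obeys Edelman's law:
$$\P\Big\{s_n(A)>\frac{t\,d}{n\sqrt{d-1}}\Big\}\longrightarrow e^{-t-t^2/2},\qquad t>0.$$
More generally, for every $|z|<\sqrt d$ the smallest singular values of $A-z$ have, after an explicit rescaling,
the same joint limit as those of a Gaussian matrix.
As an application of the method, we show that the eigenvalues of $A$ at distance of order $n^{-1/2}$
from any such $z$ converge to the Ginibre point process, which is the real one for real $z$ and the complex one otherwise.
\end{abstract}

\section{Introduction}

We fix an integer $d\ge3$ and study random matrices $A$ such that
\begin{equation}\tag{*}\label{model}
\begin{gathered}
\mbox{$A$ is uniformly distributed on the $n\times n$ zero-one matrices}\\
\mbox{with exactly $d$ ones in every row and every column.}
\end{gathered}
\end{equation}
Thus $A$ is the adjacency matrix of a random $d$-regular digraph. One may also forbid loops, that is,
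require a zero diagonal; everything below applies to both versions. The question we address is this:
{\it does a matrix with only $d$ non-zero entries in a row have the same invertibility properties as a Gaussian one?}

The smallest singular value of a standard Gaussian matrix is of order $n^{-1/2}$, and Edelman \cite{Edelman} found its limiting law.
Rudelson and Vershynin \cite{RV} obtained a lower bound of this order for i.i.d.\ subgaussian entries,
and Rebrova and Tikhomirov \cite{RT} showed that two moments suffice.
In all these models the norm of a typical row is spread over many entries.
The model \eqref{model} lies at the opposite extreme, where a bounded number of entries carry each row.
(With independent entries, this degree of sparsity would produce zero rows.)

Given $|z|<\sqrt d$, put $\F=\R$ if $z$ is real and $\F=\C$ otherwise. Let $G_n$ be an $n\times n$ matrix with
independent standard Gaussian entries over $\F$, and set
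$$\gamma(z):=\frac{d^2-|z|^2}{\sqrt{d(d-1)(d-|z|^2)}},\qquad \varrho(z):=\frac{d^2(d-1)}{(d^2-|z|^2)^2}.$$
Our first result answers the question in the affirmative.

\begin{theoA}
Let $A$ satisfy \eqref{model}, let $|z|<\sqrt d$, and let $z_n\in\F$ converge to $z$. For every fixed $m$, the vectors
$$\frac{n}{\gamma(z)}\big(s_{n-i}(A-z_n)\big)_{i=0}^{m}\qquad\mbox{and}\qquad\sqrt n\,\big(s_{n-i}(G_n)\big)_{i=0}^m$$
have the same limit in distribution. In particular, for $t>0$,
$$\lim_{n\to\infty}\P\Big\{s_n(A-z_n)>\frac{t\,\gamma(z)}{n}\Big\}=
\begin{cases}e^{-t-t^2/2},&z\in\R;\\ e^{-t^2},&z\notin\R.\end{cases}$$
\end{theoA}

Since $\|A\|=d$, the case $z=0$ determines the law of the condition number.

\begin{corA}
For $A$ satisfying \eqref{model} and every $t>0$,
$$\lim_{n\to\infty}\P\big\{\|A\|\,\|A^{-1}\|\le t\,n\sqrt{d-1}\big\}=\exp\Big(-\frac1t-\frac1{2t^2}\Big).$$
\end{corA}

The proof runs as follows. We expose the rows one at a time and perform a block Gaussian elimination.
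With suitable weights on the unexposed edges, the inverse of a typical pivot has zero diagonal, and this makes the
elimination close to a martingale. It follows that $(A-z)^{-1}$ is, up to an explicit local term and a small error, a matrix of bounded rank
built from delocalized almost null vectors. An entropy argument shows that such vectors look Gaussian.
Hence the values taken by the kernel of all but $k$ rows on the edges of the remaining $k$ rows form
a random subspace whose limiting law is invariant under certain rotations. That law is also invariant under
rearrangements of the edges. The two symmetries generate all rotations, so the subspace is uniformly distributed,
and this identifies the singular values.

\bigskip

The rotation invariance holds simultaneously for several nearby shifts, and so it gives access to the eigenvalues.
By the {\it Ginibre process over $\F$} we mean the limit in distribution of the eigenvalues of $G_n$, without any rescaling.
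Over $\C$ it is the determinantal process with kernel $\pi^{-1}\exp(\zeta\bar\zeta'-|\zeta|^2/2-|\zeta'|^2/2)$;
over $\R$ it is the Pfaffian process described in \cite{BoS}.

\begin{theoB}
Under the assumptions of Theorem~A, the point process
$$\big\{\sqrt{\varrho(z)\,n}\,(\lambda-z_n):\ \lambda\mbox{ is an eigenvalue of }A\big\},$$
counted with multiplicities, converges in distribution, in the vague topology, to the Ginibre process over $\F$.
\end{theoB}

Both theorems hold at every point of the open disc, with no averaging over $z$.
They come with no rate of convergence, and we do not treat the circle $|z|=\sqrt d$.

We now compare these statements with earlier work.
For independent entries, the bound of \cite{RV,RT} was extended to inhomogeneous matrices in \cite{LTV}.
Universality of Edelman's law is due to Tao and Vu \cite{TV}, and Che and Lopatto \cite{CL} proved it for sparse matrices
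with polynomially many non-zero entries in a row. For Ginibre statistics in the bulk of i.i.d.\ matrices, see \cite{TV2,MO,DY,Osman}.

For regular digraphs and sums of permutation matrices, lower bounds on $s_n$ were obtained in \cite{Cook,BCZ} when $d$ is at least polylogarithmic in $n$.
Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef \cite{LLTTY} showed that for large $d$ one has $s_n(A-z)\ge n^{-6}$
with probability $1-O(d^{-1/2}\log^2d)$, and they predicted the order $\sqrt d/n$ for $s_n(A)$.
For fixed $d\ge3$, Huang \cite{Huang} and M\'esz\'aros \cite{Mes} proved that $A$ is invertible with probability tending to one.
The closest result to ours is due to He and Huang \cite{HH}. For fixed $d$ they obtained an exponentially small lower bound for $s_n(A-z)$
and a polynomial one for $s_{n-1}(A-z)$, and proved that the empirical spectral distribution of $A$ converges to
the oriented Kesten--McKay law, whose density is $\varrho/\pi$. Theorem~B is the microscopic counterpart of that law.
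For undirected regular graphs of fixed degree, GOE statistics in the bulk were recently established in \cite{OAI,HHW}.

Several of our ingredients come from earlier papers.
Section~\ref{s:null} adapts the entropy method of Backhausz and Szegedy \cite{BS}, combined with
the entropic Brascamp--Lieb inequality of \cite{CC}.
Gaussianity of eigenvectors is used together with switchings in \cite{HHW}.
Our weights on the unexposed edges play the role of the tree boundary conditions of \cite{BHY}.
Recovering small singular values from a sample of the inverse is an idea of \cite{TV},
and the expansion in Lemma~\ref{pencil} is in the spirit of \cite{BCG}.

\bigskip

To prove Theorem~B, we repeat the elimination with the shift $z_n+\zeta/\sqrt n$.
When a large bounded number of rows is left, the subspace described above depends on $\zeta$ almost linearly,
and its velocity has small operator norm and an almost deterministic Hilbert--Schmidt norm.
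Rotation invariance then turns the characteristic polynomial into the determinant of a Gaussian pencil.

Sections~\ref{s:elim} and~\ref{s:null} contain the elimination and the entropy argument, and Section~\ref{s:A} proves Theorem~A.
Section~\ref{s:prelim} prepares the proof of Theorem~B, which is completed in Section~\ref{s:B}.

We end with notation. We write $[n]=\{1,\dots,n\}$, use $\|\cdot\|$ for Euclidean and operator norms, and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm.
Singular values are ordered as $s_1\ge s_2\ge\dots$.
The space of vectors in $\F^n$ supported on $[k]$ and having zero sum is denoted by $\F_0^k$.
A standard complex Gaussian variable $g$ is circular, with $\E|g|^2=1$, and ``unitary'' means ``orthogonal'' when $\F=\R$.
Positive constants $C,c$ may depend on $d$ and $z$.

\section{Eliminating the rows one at a time}\label{s:elim}

Neither theorem is affected if $z_n$ is moved by $e^{-n}$. So we assume throughout that $z_n$ is transcendental;
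it is then not an eigenvalue of any integer matrix.
We call the indices $l=0,1,\dots,d$ {\it slots}, and set $w_0=-z_n$, $w_1=\dots=w_d=1$,
\begin{equation}\label{p def}
p_0=\frac{(d-1)|z_n|^2}{d^2-|z_n|^2},\qquad p_1=\dots=p_d=\frac{d-|z_n|^2}{d^2-|z_n|^2},\qquad q_l=1-p_l.
\end{equation}
Then $\sum_l p_l=1$ and $p_lq_l=|w_l|^2/\gamma^2$, where $\gamma=\gamma(z_n)$. Note that $c\le p_1\le1/d$.

We use the configuration model. Let $j:[d]\times[n]\to[n]$ be a uniformly random $d$-to-one map,
let $j(0,\cdot)$ be an independent uniform permutation of $[n]$, and define
$$(Xx)_a:=\sum_{l=0}^d w_l\,x_{j(l,a)}.$$
After its rows are reordered by $j(0,\cdot)$, the matrix $X$ becomes $A-z_n$, with $A$ the adjacency matrix of a multigraph.
Let $\Omega_n$ be the event that $j(1,a),\dots,j(d,a)$ are distinct for each $a$ (include $j(0,a)$ in the list if loops are forbidden).
Given $\Omega_n$, the matrix $A$ satisfies \eqref{model}. It is standard that $\P(\Omega_n)\ge c$,
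so events of small probability keep a small probability under this conditioning.
Sections~\ref{s:elim}, \ref{s:null} and~\ref{s:prelim} deal with the unconditioned model.

Define unit vectors $\bv,\bc\in\F^{d+1}$, a projection $Q$, and an isometry $V:\F^n\to\F^{d+1}\otimes\F^n$ by
$$\bv_l=\sqrt{q_l/d},\qquad \bc_l=\frac{w_l}{\gamma\sqrt{q_l}},\qquad Q=I-\bv\bv^*,\qquad (Vx)(l,a)=\bc_l\,x_{j(l,a)}.$$
Vectors and matrices of size $d+1$ act on the first factor of the tensor product.
Thus $|\bc_l|^2=p_l$ and $\bv^*V=X/(\gamma\sqrt d)$. The weights are chosen so that the matrix
\begin{equation}\label{B0}
B_0:=(Q-\diag(p_l))^{-1}\quad\mbox{has entries}\quad (B_0)_{ll}=0,\quad (B_0)_{lm}=-(q_lq_m)^{-1/2}\ \ (l\ne m).
\end{equation}

Let $\HH_k=\F^{d+1}\otimes\F_0^k$, and let $V_0:\F_0^n\to\HH_n$ be $V$ followed by the orthogonal projection.
Put $m_l(b)=|\{a:j(l,a)=b\}|$. For $x\in\F_0^n$ we have
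$\|(V-V_0)x\|^2=\frac{p_1}n\sum_{l\ge1}|\langle x,m_l-1\rangle|^2$.
For $l\ge1$ the numbers $m_l(b)$ are asymptotically binomial and pairwise independent, so $\|m_l-1\|^2/n\to1-1/d$ in probability. Hence
\begin{equation}\label{V0}
\|V_0x\|\ge c\|x\|\quad\mbox{for all }x\in\F_0^n,
\end{equation}
outside an event of probability $o(1)$ determined by the $m_l$, which we discard whenever \eqref{V0} is used.

Let $F_k$ be the orthogonal projection of $\{Vx:\,Xx\in\F_0^k\}$ to $\HH_k$, let $\Pi_k$ be the orthogonal projection onto $F_k$, and set
$$L_k:=Q-\Pi_k\quad\mbox{on }\HH_k,\qquad L:=L_n.$$
Since $X$ preserves $\F_0^n$, we can write $\gamma\sqrt d\,V_0X^{-1}=\bv+Z$ on that space, with $Z=QZ$.
Then $F_k=\{\bv s+Z_ks:\,s\in\F_0^k\}$, where $Z_k$ is the compression of $Z$. Evaluating $L_k$ on $F_k$ and on $F_k^\perp$ gives
\begin{equation}\label{L inverse}
L_k^{-1}=2Q-I-Z_k\bv^*-\bv Z_k^*.
\end{equation}
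So $L_k^{-1}$ is the compression of $L^{-1}$ to $\HH_k$, and $L_{k-1}$ is a Schur complement of $L_k$.
The aim of this section is the following statement.

\begin{prop}\label{decomp}
For every $\eps>0$ there are $K$ and $M$ such that, for large $n$, with probability at least $1-\eps$,
$$L^{-1}=B_0+\Rem+WL_K^{-1}W^*,$$
where $W:\HH_K\to\HH_n$ and $\Rem$ satisfy
$$\|LW\|\le1,\qquad\sum_{a=1}^n\|W_a\|^4\le Mn,\qquad\|\Rem\|_{\HS}\le\eps n,\qquad|\{a:\|\Rem_{aa}\|>\eps\}|\le\eps n.$$
Here $W_a$ and $\Rem_{aa}$ are the blocks corresponding to $\F^{d+1}\otimes e_a$.
\end{prop}

We first describe the step from $k$ to $k-1$, for $k$ larger than a constant.
Condition on the multiplicities $m_l$ and on the rows $a>k$. Rearranging $j(l,1),\dots,j(l,k)$ within each slot
preserves the conditional law. It conjugates $\Pi_n$ by a permutation which is the identity on $\HH_n\ominus\HH_k$,
so the objects produced by the earlier steps are transformed by the same permutation.
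We may therefore regard those objects as fixed, with coordinates indexed by {\it ports} $i=(l,t)$, $t\in[k]$,
and let the $k$-th row consist of the ports $(l,t_l)$, with $t_0,\dots,t_d$ independent and uniform in $[k]$.
In one-step estimates, $\E$ refers to this choice, the index $k$ is dropped, and a prime marks the value after the step.

Let $P_l$ be the projection of $\HH_k$ onto slot $l$. To a port $i=(l,t)$ we attach the unit vector
$$u_i=e_l\otimes\sqrt{\tfrac k{k-1}}\big(e_t-\tfrac1k{\bf 1}_{[k]}\big),
\qquad\mbox{so that}\quad\sum_t u_{l,t}=0,\quad\sum_tu_{l,t}u_{l,t}^*=\tfrac k{k-1}P_l.$$
Let $T:\F^{d+1}\to\HH_k$ be the isometry $Te_l=u_{l,t_l}$, and put
$$R=I-TT^*,\quad\Gamma=T^*\Pi T,\quad B=(Q-\Gamma)^{-1},\quad\widehat B=TBT^*,\quad J=(I+\widehat B\Pi)R.$$
The range of $R$ is $\HH_{k-1}$. The Schur complement formulas, and $I+B\Gamma=BQ$, give
\begin{gather}
\Pi'=R(\Pi+\Pi\widehat B\Pi)R,\qquad L_kJ=L_{k-1},\qquad L_k^{-1}=\widehat B+JL_{k-1}^{-1}J^*,\label{step}\\
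JJ^*=I+\Pi\widehat B\Pi-\Pi^\perp\widehat B\Pi^\perp,\qquad\mbox{where }\Pi^\perp=I-\Pi.\label{JJ}
\end{gather}
We measure the deviation of the diagonal of $\Pi$ from $(p_l)$ by
\begin{gather*}
\delta_{l,t}=\langle\Pi u_{l,t},u_{l,t}\rangle-p_l,\qquad\sigma_l=\tr(P_l\Pi)-(k-1)p_l,\\
D=\sum_i\delta_i^2,\qquad\Sigma=\sum_l\sqrt{1+|\sigma_l|^2}.
\end{gather*}
Let $E=\Gamma-\diag(p_l)$, and let $\epsilon_l$ be the largest modulus of an entry of $E$ other than $E_{ll}$. Then
\begin{equation}\label{E moments}
\begin{gathered}
\E E_{ll}=\frac{\sigma_l}{k-1},\qquad\E(E_{lm}\,|\,t_l)=0,\qquad\E(|E_{lm}|^2\,|\,t_l)\le\frac Ck\quad(l\ne m),\\
\E\|E\|^2+\E(\epsilon_l^2\,|\,t_l)\le C(1+D)/k.
\end{gathered}
\end{equation}

Call the step {\it regular} if at most one of the entries $E_{lm}$, $l\le m$, exceeds a small constant $c_0$ in modulus.
We claim that $\|B\|\le C$ at a regular step. It suffices to bound $\det(I-B_0E)$ away from zero when only one of these entries is non-zero.
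If that entry is diagonal, the determinant equals $1$. If it is $E_{lm}$ with $l\ne m$, the determinant is $|1+E_{lm}/\sqrt{q_lq_m}|^2$,
and $\Gamma\ge0$ gives $|E_{lm}|^2\le p_lp_m\le q_lq_m-p_1$, because $d\ge3$.

The process will be stopped at the first irregular step. At such a step we {\it redefine} $B:=B_0$ and compute the primed quantities with this value.
The identities $B-B_0=BEB_0=B_0EB$ and the vanishing diagonal of $B_0$ give
\begin{equation}\label{B expansion}
\|B-B_0-B_0EB_0\|\le C\|E\|^2,\qquad|(B-B_0)_{lm}|\le C\min(\epsilon_l,\epsilon_m)
\end{equation}
at regular steps, and at irregular ones these bounds are trivial.

A random variable or vector $\eta$ depending on the step is called {\it negligible} if
$$\|\E\eta\|\le Ck^{-5/4}\qquad\mbox{and}\qquad\E\|\eta\|^2\le Ck^{-3/2}.$$
By Doob's inequality, the maximal partial sum of negligible increments over the steps $k>K$ has $L^2$-norm at most $CK^{-1/4}$.

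\begin{lemma}\label{one step}
Assume that $D\le k^{1/4}$.
\begin{enumerate}
\item[a)] The step is irregular with probability at most $Ck^{-3/2}$. In particular, a bounded variable supported on irregular steps is negligible.
\item[b)] Let $\chi_l\in[0,C]$ depend only on $t_l$, with $\E\chi_l^2\le C/k$. Then $\sum_{l,m}\chi_l\chi_m|(B-B_0)_{lm}|$ is negligible.
\item[c)] For fixed unit vectors $\phi,\psi$, the variable $\langle\widehat B\phi,\psi\rangle$ is negligible.
\end{enumerate}
\end{lemma}
\begin{proof}
Two given diagonal entries of $E$ are large with probability at most $CD^2/k^2$.
For any other pair of entries, one is off-diagonal and involves a variable $t_m$ on which the other does not depend.
By \eqref{E moments}, both are large with probability at most $C(1+D)/k^2$. This proves a).

The sum in b) is at most $C\sum_l\chi_l^2\epsilon_l$. Conditioning on $t_l$, we find that its mean is $O(k^{-11/8})$ and its second moment is $O(k^{-7/4})$.

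For c), apply b) with $\chi_l=|(T^*\phi)_l|+|(T^*\psi)_l|$ to replace $B$ by $B_0$.
The result is a sum of products of two independent centered factors, each of variance $O(1/k)$.
\end{proof}

The next lemma shows that the diagonal of $\Pi$ is stable.

\begin{lemma}\label{drift}
If $D,\Sigma\le k^{1/4}$, then
$$\E D'\le\Big(1-\frac ck\Big)D+\frac Ck,\qquad\E\Sigma'\le\Big(1-\frac ck\Big)\Sigma+\frac{C(1+D)}k.$$
\end{lemma}
\begin{proof}
Below, $o(1)$ refers to $k\to\infty$. Put $\pi_{lm}=p_m/q_l$ for $m\ne l$, and $\pi_{ll}=0$.
This is a stochastic matrix. Since $d\ge3$, each row has two entries bounded away from zero,
and any two rows have such entries in a common column.

{\it The bound for $D'$.} Let $\Delta$ be the diagonal part of $E$, let $B_1=B_0+B_0\Delta B_0$, and set
$\rho=\|E-\Delta\|+\sum_{l\ne m}|E_{ll}E_{mm}|$. Then $\E\rho^2\le C/k$.
At a regular step, $B-B_1=B(E-\Delta)B_0+(B-B_0)\Delta B_0$, so $\|B-B_1\|\le C\rho$ by \eqref{B expansion}.
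The same holds at an irregular step, where $\rho\ge c$.
Observe that $(B_1)_{mm'}$ does not depend on $t_m$ or $t_{m'}$, and that $(B_1)_{mm}=\sum_{l\ne m}E_{ll}/(q_lq_m)$.

For a port $i=(l,t)$ that was not chosen, $u_i'=(1+O(k^{-2}))(u_i+u_{l,t_l}/(k-1))$. Writing $g_i=T^*\Pi u_i$, we get from \eqref{step}
\begin{gather*}
\delta_i'=\delta_i+a_i+b_i+r_i+\tilde r_i,\\
a_i=\sum_m(B_1)_{mm}|g_i(m)|^2,\qquad b_i=\sum_{m\ne m'}(B_1)_{mm'}\,g_i(m')\overline{g_i(m)},
\end{gather*}
where $|r_i|\le C\rho\|g_i\|^2$ and $\|\tilde r\|\le C/k$. Set these four terms equal to zero at the chosen ports. Then
\begin{equation}\label{D expansion}
\E D'=(1-1/k)D+2\,\E\langle\delta,a+b+r+\tilde r\rangle+\E\|a+b+r+\tilde r\|^2.
\end{equation}
The variables $g_i(m)$, $m=0,\dots,d$, are independent and centered, with variances $O(1/k)$, and $\sum_i\|g_i\|^2\le C$.
Consequently, $\E(\|b\|^2+\|r\|^2)\le C/k$.

In $\|a\|^2$, the terms involving two different values of $m$ have total mean $O(1/k)$.
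The sum of $|g_i(m)|^2$ over the remaining ports is at most $\frac k{k-1}\Gamma_{mm}-\Gamma_{mm}^2$.
This bound is independent of $(B_1)_{mm}$ and has mean square $p_m^2q_m^2+o(1)$.
Since $|\E E_{ll}|\le Ck^{-3/4}$, we obtain
$$\E\|a\|^2\le\sum_l\E E_{ll}^2\Big(\sum_m\pi_{lm}^2+o(1)\Big)+\frac Ck\le\frac{(1-c)D+C}k.$$

We turn to the middle term of \eqref{D expansion}. We have $\E b_i=0$, because one of $m,m'$ differs from the slot of $i$.
Next, $|\E a_i|\le Ck^{-7/4}$. By the Cauchy--Schwarz inequality,
$$\E|\langle\delta,r\rangle|\le C(\E\rho^2)^{1/2}\Big(\E\sum_i\delta_i^2\|g_i\|^2\Big)^{1/2}\le C\sqrt D/k.$$
So the middle term is $O(\sqrt D/k)$. Altogether $\E D'\le(1-c/k)D+C(1+\sqrt D)/k$, which gives the first bound with a smaller $c$.

{\it The bound for $\Sigma'$.} By \eqref{step},
$$\sigma_l'-\sigma_l=-E_{ll}+\tr(BM_l),\qquad M_l:=T^*\Pi P_l\Pi T-\Gamma e_le_l^*\Gamma.$$
The off-diagonal entries of $M_l$ are centered and have second moments $O(1/k)$.
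Hence $\E|\sigma_l'-\sigma_l|^2\le C(1+D)/k$, and those entries contribute $O((1+D)/k)$ to the mean.
On the diagonal, $(M_l)_{mm}=\nu_{lm}+O(\|E\|^2)$, where
$$\nu_{lm}:=(T^*\Pi P_l\Pi T)_{mm}-{\bf 1}_{\{l=m\}}\Gamma_{mm}^2\ge0$$
depends only on $t_m$, and $\sum_l\E\nu_{lm}=p_mq_m+o(1)$.
The entry $(B_0EB_0)_{mm}$ is independent of $t_m$. So \eqref{E moments} and \eqref{B expansion} give
$$\E(\sigma_l'-\sigma_l)=\frac{\widehat\sigma_l-\sigma_l}{k-1}+O\Big(\frac{1+D}k\Big),\qquad
\widehat\sigma_l:=\sum_m\E\nu_{lm}\sum_{l'\ne m}\frac{\sigma_{l'}}{q_{l'}q_m}.$$
Now $\sum_l\sigma_l=0$, and therefore
$$\sum_l|\widehat\sigma_l|\le\sum_m\Big|\sum_l\pi_{lm}\sigma_l\Big|+o(1)\sum_l|\sigma_l|\le(1-c)\sum_l|\sigma_l|.$$
Indeed, equality in the triangle inequality would force all $\sigma_l$ to have the same direction, and compactness gives a uniform gain.
This argument also applies to vectors $\sigma_l$ in a Hilbert space.
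Finally, $\sigma\mapsto\sqrt{1+|\sigma|^2}$ has gradient $\sigma/\sqrt{1+|\sigma|^2}$ and a bounded Hessian,
so Taylor's formula gives the second bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{decomp}]
The projections $\Pi_n$ and $VV^*$ differ by an operator of bounded rank, and the diagonal of $VV^*$ equals $p_l$ on slot $l$.
So $D_n,\Sigma_n\le C$. Put $\mathcal V_k=C_1D_k+\Sigma_k$ with $C_1$ large.
Let $\Good_k$ be the event that $\mathcal V_m\le m^{1/4}$ for all $m\ge k$ and that all steps $m>k$ are regular.
Replace $\mathcal V_k$ by zero unless $\Good_{k+1}$ holds and step $k+1$ is regular.

By Lemma~\ref{drift}, the conditional mean of $\mathcal V_{k-1}$ is at most $(1-c/k)\mathcal V_k+C/k$, whence $\E\mathcal V_k\le C$.
For $m\le k\le2m$, the sequence $\mathcal V_k+C(k-m)/m$ is a non-negative supermartingale as $k$ decreases,
so it exceeds $m^{1/4}$ with probability at most $Cm^{-1/4}$. Summing over dyadic $m$ and using Lemma~\ref{one step}a), we get
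\begin{equation}\label{good}
\P(\Good_K)\ge1-CK^{-1/4}.
\end{equation}

Let $W_n=I$ and $W_{k-1}=W_kJ_k$, and take $W=W_K$. By \eqref{step}, $LW=L_K$, which has norm at most one, and
$$\Rem=\sum_{k>K}W_k\widehat B_kW_k^*-B_0.$$
The vectors $h_a=\sqrt{a/(a-1)}\,(e_a-{\bf 1}_{[a]}/a)$, $2\le a\le n$, form an orthonormal basis of $\F_0^n$.
Take $e=e_l\otimes h_a$ and put $\phi_k=W_k^*e$. Then $\phi_k=e$ for $k\ge a$, and $\|\phi_{a-1}\|\le C$ on $\Good_{a-1}$.
For $k<a$ the vector $\phi_k$ is determined by the earlier steps, and $\phi_{k-1}=J_k^*\phi_k$.
By \eqref{JJ} and Lemma~\ref{one step}c), step $k$ multiplies $\E(\|\phi_k\|^4{\bf 1}_{\Good_k})$ by at most $1+Ck^{-5/4}$. Thus
\begin{equation}\label{fourth}
\E\big(\|\phi_k\|^4{\bf 1}_{\Good_k}\big)\le C.
\end{equation}
If $y=\sum_a\hat y_ah_a$, then $|y_a|\le|\hat y_a|+2\sum_{m>a}|\hat y_m|/m$, so $\|y\|_4\le C\|\hat y\|_4$ by the dual Hardy inequality.
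Together with \eqref{fourth}, this gives $\E({\bf 1}_{\Good_K}\sum_a\|W_a\|^4)\le Cn$.

Now let $\tilde e=e_m\otimes h_b$ with $K<b\le a$, and $\psi_k=W_k^*\tilde e$. Consider the terms $\langle\widehat B_k\phi_k,\psi_k\rangle$.
They vanish for $k>b$. For $k=b<a$ the term has mean square $O(1/b)$.
For $k=b=a$ it equals $(B_0)_{ml}$, up to an error of mean square $O(b^{-3/4})$.
For $k<b$ it is $\|\phi_k\|\|\psi_k\|$ times a negligible variable. Using \eqref{fourth}, we conclude that
$$\E\big(|\langle\Rem e,\tilde e\rangle|^2{\bf 1}_{\Good_K}\big)\le CK^{-1/2}.$$
Hence $\E(\|\Rem\|_{\HS}^2{\bf 1}_{\Good_K})\le CK^{-1/2}n^2+CK$.

The projection of $e_n$ onto $\F_0^n$ is a multiple of $h_n$, so the same estimate applies to $\Rem_{nn}$.
Since $W=L^{-1}L_K$, the law of $\Rem$ is invariant under permutations of the rows $a>K$, and all the blocks $\Rem_{aa}$, $a>K$, have the same law.
It remains to apply \eqref{good} and Markov's inequality, with $K$ and $M$ large.
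\end{proof}

\section{Almost null vectors}\label{s:null}

In this section $w_l,p_l,q_l,\gamma$ and $X$ are evaluated at the limit point $z$.
Let $\Sl=\{l:w_l\ne0\}$, so that slot $0$ is left out exactly when $z=0$. Put
$$\bn=(\sqrt{p_l})_{l\in\Sl},\qquad H=\bn^\perp\subset\F^{\Sl},\qquad\kappa=\dim H=\sum_{l\in\Sl}q_l\ge2.$$
Let $x,u$ be $n\times r$ matrices over $\F$, with rows $x_b$ and $u_a$. The {\it star} of row $a$ is the pair
$$(u_a,y_a),\qquad y_a:=\Big(\frac{w_l}{|w_l|}\sqrt{q_l}\,x_{j(l,a)}\Big)_{l\in\Sl}.$$
Note that $\bn^*y_a=(Xx)_a/\gamma$. A {\it Gaussian star law} is the law of a pair $(\eta C_1,\xi C_2)$, where $C_1,C_2$ are fixed $r\times r$ matrices,
$\eta$ is a standard Gaussian row vector, and the $r$ columns of $\xi$ are standard Gaussian vectors in $H$, all independent.

\begin{prop}\label{waves}
Fix $r$ and $M$, and let $\eps_n\to0$. Let $x,u$ depend on $j$ in any way and satisfy
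$$\|x\|_{\HS}+\|u\|_{\HS}\le M\sqrt n,\qquad\|Xx\|_{\HS}+\|X^*u\|_{\HS}\le\eps_n\sqrt n.$$
Then the L\'evy--Prokhorov distance from the empirical law of the stars to the set of Gaussian star laws tends to zero in probability.
\end{prop}

We write $h$ for differential entropy. Let $f_l$ be the normalized projection of $e_l$ onto the real part $H_\R$ of $H$.
Then $\sum_lq_lf_lf_l^*$ is the identity of $H_\R$, and $f_l^*y=y(l)/\sqrt{q_l}$ for $y\in H$.
The following lemma is a case of the entropic Brascamp--Lieb inequality \cite{CC}; we include its proof.

\begin{lemma}\label{BL}
Let $\xi\in H_\R\otimes\R^N$ be the sum of a square integrable vector and an independent, non-degenerate, isotropic Gaussian vector. Then
$h(\xi)\le\sum_lq_lh(f_l^*\xi)$. Equality holds only if $\xi$ is Gaussian, with covariance of the form $I\otimes C_0$.
\end{lemma}
\begin{proof}
Let $\xi_t$ be $\xi$ plus an independent Brownian motion, and let $e^{-\psi_t}$ be its density.
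The difference of the two sides tends to zero as $t\to\infty$.
The score function of $f_l^*\xi_t$ is $-\E(f_l^*\nabla\psi_t\,|\,f_l^*\xi_t)$. Hence de Bruijn's identity gives
$$\sum_lq_lh(f_l^*\xi)-h(\xi)=\frac12\int_0^\infty\sum_lq_l\,\E\big\|f_l^*\nabla\psi_t-\E(f_l^*\nabla\psi_t\,|\,f_l^*\xi_t)\big\|^2dt\ge0.$$
In the case of equality, for some $t$ each $f_l^*\nabla\psi_t(y)$ is a function of $f_l^*y$.
The Hessian of $\psi_t$ at $y$ then maps $f_l\otimes v$ to $f_l\otimes M_lv$, where the matrix $M_l$ depends only on $f_l^*y$.
The vectors $f_l$ satisfy a single linear relation, and all its coefficients are non-zero. So the matrices $M_l$ coincide.
They are constant, because $f_1$ and $f_2$ are linearly independent. Thus $\xi_t$, and hence $\xi$, has the stated form.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{waves}]
Realize $j$ by uniform matchings between row and column half-edges, one matching for the slots $1,\dots,d$ and, if $z\ne0$, another for slot $0$.
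Define the star of a column in the same way as that of a row, exchanging $x$ with $u$ and $w_l$ with $\bar w_l$.

Suppose that the statement fails. By compactness, along a subsequence there are events $\mathcal B_n$ of probability $e^{-o(n)}$
on which the empirical laws of the row and column stars converge uniformly to fixed laws $\mu,\mu'$, and $\mu$ is not a Gaussian star law.
We can take $\P(\mathcal B_n)$ to decay arbitrarily slowly. So we may also assume that on $\mathcal B_n$ the bipartite graph converges locally to the regular tree.
We condition on $\mathcal B_n$. Both $\mu$ and $\mu'$ have finite second moments, and under both the second component lies in $H^r$.

{\it Adding noise.} Fix $\tau>0$. Given the matchings, add to the columns of $x$ and $u$ independent centered Gaussian vectors with covariances
$\tau(X^*X+\tau^2)^{-1}$ and $\tau(XX^*+\tau^2)^{-1}$, respectively. Call the result $(\tilde x,\tilde u)$.

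On the tree, the usual Schur recursion for the resolvent produces positive numbers $g_l=g_l(\tau)$, with $g_1=\dots=g_d$ and
$$g_l(g-g_l)=|w_l|^2,\qquad g:=\tau+\sum_{l\in\Sl}g_l.$$
The noise on the tree has variance $1/g$ at each vertex. On the neighbours of a row its inverse covariance is
$\diag(g-g_l)+\tau^{-1}\bar ww^T$, whose determinant is $(g/\tau)\prod_l(g-g_l)$.
Let $\nu,\nu'$ be the corresponding laws of the row and column stars.

In the finite graph, the covariance operators are bounded and are uniformly approximated by polynomials in $X^*X$ or $XX^*$.
So the noise has almost the tree law on most stars, and it is almost independent on most pairs of stars.
Therefore the empirical star laws of $(\tilde x,\tilde u)$ converge in probability to $\mu*\nu$ and $\mu'*\nu'$. Moreover,
\begin{equation}\label{logdet}
\lim\frac1n\log\det(X^*X+\tau^2)=2\log g+\sum_{l\in\Sl}\log(1-g_l/g),
\end{equation}
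since both sides have derivative $2/g$ in $\tau$ and equal $2\log\tau+o(1)$ at infinity.

{\it Counting.} A pair of limiting star laws determines, for each of the two matchings, the law of the values at the two ends of a random edge.
For $l\in\Sl$, let $\mu_l$ be this law for the matching that contains slot $l$. Define
$$\mathcal E(\mu,\mu'):=h(\mu)+h(\mu')-\sum_{l\in\Sl}h(\mu_l),$$
where, for now, the entropy of a star is computed in the unscaled coordinates $(u_a,(x_{j(l,a)})_l)$.
By \eqref{logdet} and the determinant found above, the entropy of $(\tilde x,\tilde u)$ given the matchings is $n\,\mathcal E(\nu,\nu')+o(n)$.
We claim that
\begin{equation}\label{entropy ineq}
\mathcal E(\mu*\nu,\mu'*\nu')\ge\mathcal E(\nu,\nu').
\end{equation}
Round $(\tilde x,\tilde u)$ to a grid of mesh $\beta$, and write ${\rm Ent}$ for Shannon entropy. Then
\begin{align*}
&{\rm Ent}(\mbox{matchings})+{\rm Ent}(\mbox{rounded values}\,|\,\mbox{matchings})\\
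&\qquad\le{\rm Ent}(\mbox{row stars})+{\rm Ent}(\mbox{column stars})+{\rm Ent}(\mbox{matchings}\,|\,\mbox{all stars}).
\end{align*}
The first term on the left is the logarithm of the number of all matchings, up to $o(n)$.
The second is at least $n\,\mathcal E(\nu,\nu')-2nN\log\beta+o(n)$, where $N=\dim_\R\F^r$.
By subadditivity, each of the first two terms on the right is at most $n$ times the entropy of the rounded limiting star, plus $o(n)$.
Here we use that entropy is continuous on laws on a grid with bounded second moments.

The stars label every half-edge by the values at both ends of its edge, and a matching must join equal labels.
If a matching has $n'$ edges, of which $n_s$ carry the label $s$, then the fraction of admissible matchings is $\prod_sn_s!/n'!$.
By Stirling's formula, after merging all but finitely many labels, the lower limit of $-\frac1{n'}\log$ of this fraction is at least the entropy of the rounded edge law.
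Now divide by $n$, and let first $n\to\infty$ and then $\beta\to0$. The multiples of $\log\beta$ cancel, and \eqref{entropy ineq} follows.

{\it The limit $\tau\to0$.} The numbers $\hat p_l=g_l/g$ satisfy $\hat p_l(1-\hat p_l)=|w_l|^2/g^2$ and $\sum_l\hat p_l=1-\tau/g$, and $g\ge2$.
If $z\ne0$, the inequality $1-\hat p_0\ge d\hat p_1$ gives $\hat p_0\le|z|^2/d<1$. It follows that $\hat p_l\to p_l$ and $g\to\gamma$.

Under $\nu$, write $y$ as the sum of its regression on $\bn^*y$ and an independent Gaussian vector in $H^r$.
The first summand contributes the same amount to both sides of \eqref{entropy ineq}.
The second converges to the isotropic Gaussian vector in $H^r$ with variance $1/\gamma$. The same holds for columns.
The entropy of a Gaussian convolution is continuous in its non-degenerate covariance.
So \eqref{entropy ineq} remains true for the limiting noise, with the entropies of stars now taken on $\F^r\times H^r$.

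{\it Equality.} From now on the stars include this limiting noise. Let $h(u)$ and $h(x)$ be the entropies of the values at a row and at a column,
and let $I_l$ be the mutual information between the two ends of an edge of slot $l$, computed from the edge law of its matching. Put
$$\mathcal D=h(u)+\kappa h(x)-h(\mbox{row star}),\qquad\mathcal D'=h(x)+\kappa h(u)-h(\mbox{column star}).$$
These numbers and all $I_l$ vanish for pure noise. So \eqref{entropy ineq} says that
$$\mathcal D+\mathcal D'\le\sum_{l\in\Sl}I_l.$$
Let $(u,y)$ be the row star after a random permutation of the slots $1,\dots,d$.
Then $\mathcal D$ is the sum of three non-negative terms: the gain of entropy under this symmetrization,
the mutual information $I(u;y)$, and the deficit of $y$ in Lemma~\ref{BL}. In particular $\mathcal D\ge I_0$, where $I_0:=0$ if $z=0$.
Applying Lemma~\ref{BL} conditionally on $u$, we also get $\mathcal D\ge\sum_lq_lI_l$.

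Since $q_1>\max(p_0,1/2)$, there is $\alpha\in(0,1)$ with $\alpha p_0<1/2<\alpha q_1$. Combining the last two bounds, we get
$$\mathcal D\ge(1-\alpha p_0)I_0+\alpha q_1\sum_{l\ge1}I_l\ge\Big(\frac12+c\Big)\sum_lI_l,$$
and likewise for $\mathcal D'$. Hence $\mathcal D=\mathcal D'=0$.

Thus the row star is symmetric, $u$ is independent of $y$, and $y$ is Gaussian with real covariance $I\otimes C_0$.
The column star shows that $u$ is Gaussian. All the $x_{j(l,a)}$ have the same law.
Their common mean is annihilated by $\sum_lw_l=d-z\ne0$, so it is zero.
If $z\notin\R$, this law is invariant under multiplication by $w_0/|w_0|\ne\pm1$, so it is circular. The same applies to $u$.
Dividing characteristic functions to remove the noise, we find that $\mu$ is a Gaussian star law, which is a contradiction.
\end{proof}

\section{The smallest singular value --- proof of Theorem~A}\label{s:A}

In this section we condition on $\Omega_n$. The law of $j$ is still invariant under permutations of the rows.
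For fixed $k$, it is also invariant, up to $o(1)$ in total variation, under rearrangements of $j(l,1),\dots,j(l,k)$ within the slots.
Indeed, with probability $1-o(1)$ all the values in the first $k$ rows are distinct, and then $\Omega_n$ is unaffected.

Let $\bS$ be the diagonal matrix with $\bS_{ll}=\sqrt{q_l/p_l}$ for $l\in\Sl$, and $\bS_{00}=1$ if $z=0$.
We regard $\F^\Sl$ as a subspace of $\F^{d+1}$. Define
\begin{gather*}
U:=\gamma\,\bS VX^{-1},\qquad\tilde\bn:=\sqrt d\,\bS^{-1}\bv,\\
\Lambda_n:=\Big(\frac{\gamma}{n\,s_{n+1-m}(X)}\Big)_{m\le n}\in\ell_2,\qquad\theta_n:=\max(1,\|\Lambda_n\|).
\end{gather*}
Then $\tilde\bn^*U=I$, and $\tilde\bn_l=\sqrt{p_l}$ for $l\in\Sl$. Since $\bS V$ is a multiple of an isometry,
the singular values of $U$ are $(\sqrt\kappa+o(1))\,n\Lambda_n$.
We view $U$ as an $n\times n$ array of vectors in $\F^{d+1}$, and write $U^{(k)}$ for its upper left $k\times k$ corner.
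The range of $U^{(k)}$ consists of the restrictions of $\bS Vx$ to the first $k$ rows, over all $x$ annihilated by the other rows of $X$. Hence
\begin{equation}\label{perm}
\mbox{any limit law of $\ran U^{(k)}$ is invariant under permutations within slots.}
\end{equation}

\begin{lemma}\label{array}
Every sequence of dimensions has a subsequence along which
$$\Big(\theta_n,\ \frac{\Lambda_n}{\theta_n},\ \frac{U-\bn\otimes I}{\theta_n}\Big)\longrightarrow(\theta,\lambda,Y),
\qquad Y_{ab}=\sum_m\lambda_m\,\xi_m(a)\overline{\eta_m(b)},$$
in distribution. The three components converge in $[1,\infty]$, in $\ell_2$, and entrywise.
The $\xi_m(a)\in H$ and $\eta_m(b)\in\F$ are standard Gaussian, independent of each other and of $(\theta,\lambda)$.

If several sequences $z_n\to z$ are treated together, then any joint limit of the pairs $(\theta,Y^{(k)})$ is invariant under
$Y^{(k)}\mapsto O_1Y^{(k)}O_2$, for any unitary $O_1$ on $H\otimes\F^k$ and $O_2$ on $\F^k$ common to all the sequences.
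\end{lemma}
\begin{proof}
We first check that $\|L_K^{-1}\|/\theta_n$ is tight for fixed $K$. By \eqref{L inverse}, $\|L^{-1}\|_{\HS}\le Cn\theta_n$.
By exchangeability of the rows, each off-diagonal block of $L^{-1}/\theta_n$ is therefore tight.
In Proposition~\ref{decomp}, applied with an arbitrary $\eps$, the last term has bounded rank and Hilbert--Schmidt norm $O(n\theta_n)$.
So the norms of its diagonal blocks have sum at most $C_\eps n\theta_n$.
Thus all but $2\eps n$ diagonal blocks of $L^{-1}/\theta_n$ are bounded in terms of $\eps$.
By exchangeability each diagonal block is tight, and the claim follows.

Next we remove the centering. Given $X$, the slots $1,\dots,d$ are ordered uniformly and independently in different rows.
This gives $\E(\|(V-V_0)x\|^2\,|\,X)\le\|x\|^2/n$ for $x\in\F_0^n$.
So $U$ differs from $d^{-1/2}\bS(\bv+Z)$, extended by zero on constant vectors, by an operator of bounded rank
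and of norm $o(n\theta_n)$ in probability.

By \eqref{L inverse}, $Z=-QL^{-1}\bv$. By \eqref{B0}, the vector $\bv-QB_0\bv$ has coordinates $p_l\sqrt{d/q_l}$,
so its image under $d^{-1/2}\bS$ tends to $\bn$. Fix $\eps>0$. On the event of Proposition~\ref{decomp} we obtain
$$\frac{U-\bn\otimes I}{\theta_n}=\Phi M_0\Psi^*+\Rem_0,\qquad\Phi=\bS QW,\quad\Psi=\bv^*W,\quad M_0=-\frac{L_K^{-1}}{\sqrt d\,\theta_n}.$$
Outside an event of probability $o(1)$, the remainder $\Rem_0$ satisfies the same bounds as $\Rem$, with $C\eps$ in place of $\eps$.

Let $y$ be a column of $W$ in an orthonormal basis of $\HH_K$. Then $\|y\|=O(\sqrt n)$ and $\|Qy-\Pi_ny\|\le1$.
Write $\Pi_ny=V_0x$ and $u=\bv^*y$. By \eqref{V0}, $\|x\|=O(\sqrt n)$. The vectors
$$Xx=\gamma\sqrt d\,\bv^*(\Pi_n-Q)y\qquad\mbox{and}\qquad X^*u=\gamma\sqrt d\,V_0^*(\Pi_n-Q)y$$
are bounded. Since $z_n\to z$, Proposition~\ref{waves} applies to all these $x$ and $u$ together.
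Its limit laws are centered, so we may replace $V$ by $V_0$ in the stars.
Hence the empirical law of the rows $(\Psi_a,\Phi_a)$ converges, along a subsequence, to a random Gaussian star law,
with matrices $C_1,C_2$. By the fourth moment bound on $W$,
$$\Psi^*\Psi/n\to C_1^*C_1,\qquad\Phi^*\Phi/n\to\kappa\,C_2^*C_2.$$
We may assume that $M_0$ converges as well.

By exchangeability, we may replace the first $k$ rows by $k$ rows sampled at random, independently of $j$.
The sample of $\Phi M_0\Psi^*$ converges to $\sum_m\lambda_m'\xi_m\eta_m^*$, where $\lambda'$ lists the singular values of $C_2M_0C_1^*$.
These are also the limits of the singular values of $\Phi M_0\Psi^*/(n\sqrt\kappa)$.
By Mirsky's inequality, the latter are within $C\eps$ of $\Lambda_n/\theta_n$ in $\ell_2$. In particular, $\Lambda_n/\theta_n$ is tight in $\ell_2$.
The sample of $\Rem_0$, including its diagonal, tends to zero in probability with $\eps$. Letting $\eps\to0$ proves the first statement.

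For the second, apply Proposition~\ref{waves} to the columns coming from all the sequences at once.
The limiting samples of the matrices $\Phi$ and of the matrices $\Psi$ are conditionally independent,
and they are invariant under $O_1$ and $O_2^*$, respectively.
\end{proof}

We can now rule out singular values of order $o(1/n)$.

\begin{lemma}\label{tight}
In Lemma~\ref{array}, $\theta<\infty$ almost surely.
\end{lemma}
\begin{proof}
Take $k=2$ and write $Y$ for $Y^{(2)}$. Let the columns of $O_n$ be an orthonormal basis of $\ran U^{(2)}$, and put $S_n=\tilde\bn^*O_n$,
so that $U^{(2)}S_n=O_n$. Pass to a joint limit $O,S$.
Let $e=e_1-e_2\in\F^2$, and let $b$ be the copy of $e$ in slot $1$.
The transposition of the two ports of slot $1$ is $I-bb^*$, and it replaces $S$ by
$$\widetilde S=S-\sqrt{p_1}\,e\,b^*O.$$
By \eqref{perm}, the ranks of $S$ and $\widetilde S$ have the same law.
Given $\theta$, $\lambda$ and the $\eta_m$, the variable $b^*Ye$ is a centered Gaussian, almost surely non-degenerate when $\lambda\ne0$.

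If $\theta<\infty$, then $S$ is invertible and $OS^{-1}=\bn\otimes I+\theta Y$. Hence
$$\det\widetilde S/\det S=1-2p_1-\theta\sqrt{p_1}\,b^*Ye.$$
This is almost surely non-zero, since $p_1<1/2$. So the two ranks are equal.

If $\theta=\infty$, then $\|\lambda\|=1$, so $b^*Ye\ne0$. Dividing $U^{(2)}S_n=O_n$ by $\theta_n$ gives $YS=0$, whence $e\notin\ran S$.
Also $Ye=Ov$ for some $v$, with $Sv=0$ and $b^*Ov\ne0$. So the rank of $\widetilde S$ exceeds that of $S$.
Since the ranks have the same law, this case has probability zero.
\end{proof}

From now on we absorb $\theta$ into $\lambda$ and $Y$, so that $\Lambda_n\to\lambda$ and $U\to\bn\otimes I+Y$.

\begin{prop}\label{Haar}
Let $k\ge2$. The law of $\widehat F_k:=\ran(\bn\otimes I+Y^{(k)})$ is invariant under all unitary maps of $\F^\Sl\otimes\F^k$.
The same is true of the joint law of the subspaces obtained from countably many sequences $z_n\to z$.
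\end{prop}
\begin{proof}
Let $\mathfrak G$ be the closed group of unitary maps that preserve the joint law. Put $E_1=H\otimes\F^k$ and $E_2=\bn\otimes\F^k$.
By Lemma~\ref{array}, $\mathfrak G$ contains the product of the unitary groups of $E_1$ and $E_2$.
By \eqref{perm}, which holds jointly, it contains a transposition $\pi$ with $\pi E_1\ne E_1$.

The $\mathfrak G$-orbit of a unit vector of $E_1$ contains the unit sphere of $\pi E_1$.
This sphere is connected, and it meets $E_1$ because $\kappa\ge2$. So the distance to $E_1$ takes an interval of values on the orbit.
The product group is transitive on each level set of this distance. Hence the orbit has an interior point, and so it is open in the unit sphere.
It is also compact, so it is the whole sphere.
By conjugation, $\mathfrak G$ contains every unitary map that fixes a hyperplane pointwise, and these maps generate the unitary group.
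\end{proof}

We need one fact about Gaussian matrices. Put $\lambda_i^{(k)}=1/(\sqrt k\,s_{k+1-i}(G_k))$.
Deleting $i\ge2$ columns, and using interlacing and the mean of an inverse Wishart matrix, we get $\E\sum_{m>i}(\lambda_m^{(k)})^2\le1/(i-1)$.
Also, $\lambda_1^{(k)}$ is tight by \cite{Edelman}. So $\sum_i\sqrt i\,(\lambda_i^{(k)})^2$ is tight, and by monotonicity in $i$,
\begin{equation}\label{Gauss tight}
\sup_i\,i^{3/4}\lambda_i^{(k)}\quad\mbox{is tight as }k\to\infty.
\end{equation}

\begin{proof}[Proof of Theorem~A]
By Proposition~\ref{Haar}, $\widehat F_k$ is distributed as the range of a standard Gaussian matrix.
Hence $Y^{(k)}$ has the law of $G'G_k^{-1}$, where $G'$ is an independent $\kappa k\times k$ standard Gaussian matrix.
We compare the largest singular values of these two matrices, divided by $k\sqrt\kappa$, as $k\to\infty$.

For $Y^{(k)}$ they converge in probability to $\lambda_1,\lambda_2,\dots$. Indeed, the law of large numbers applies to the first $m$ terms of the series defining $Y$,
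and the conditional mean of the squared Hilbert--Schmidt norm of the normalized remainder is $\sum_{i>m}\lambda_i^2$.

For the Gaussian matrix, given $G_k$, the mean squared Hilbert--Schmidt norm of
$$\frac1k\,(G_k^{-1})^*\Big(\frac{G'^*G'}{\kappa k}-I\Big)G_k^{-1}$$
is at most $Ck^{-1}\|\lambda^{(k)}\|^4$, which tends to zero in probability by \eqref{Gauss tight}.
So its normalized singular values are $\lambda_i^{(k)}+o(1)$.

Therefore $\lambda^{(k)}$ converges to $\lambda$ in finite-dimensional distributions.
This determines the law of $\lambda$, whatever the subsequence. The explicit limits for the smallest singular value are those of \cite{Edelman}.
\end{proof}

\section{Local eigenvalue statistics --- Preliminaries}\label{s:prelim}

We now let the shift vary. If $\F=\R$, all spaces are complexified.
Let $X(\zeta)$ be the matrix $X$ with $z_n$ replaced by $z_n(\zeta)=z_n+\zeta/\sqrt n$.
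Define $p_l(\zeta)$ and $q_l(\zeta)$ by \eqref{p def}, with $|z_n|^2$ replaced by $z_n(\zeta)\bar z_n$, and put
$$\bc_l(\zeta)=\bc_l\frac{p_l(\zeta)}{p_l},\qquad\br_l(\zeta)=\bv_l\frac{q_l(\zeta)}{q_l},\qquad Q(\zeta)=I-\bv\,\br(\zeta)^T.$$
These functions are holomorphic and bounded for $|\zeta|\le c\sqrt n$, also when $z=0$.
Let $V(\zeta)$, $V_0(\zeta)$ and $F_k(\zeta)$ be defined as before, using $\bc(\zeta)$ and $X(\zeta)$. We have
\begin{equation}\label{p zeta}
\sum_lp_l(\zeta)=1,\qquad p_0(\zeta)q_0(\zeta)=z_n(\zeta)\bar z_n\,p_1(\zeta)q_1(\zeta).
\end{equation}
Consequently $V^*V(\zeta)=I$, the matrix $Q(\zeta)$ is a projection with kernel spanned by $\bv$, and $\br(\zeta)^TV(\zeta)$ is a non-vanishing scalar multiple of $X(\zeta)$.
The matrix
$$B_0(\zeta):=\big(Q(\zeta)-\diag(p_l(\zeta))\big)^{-1}=\diag\big(q_l/q_l(\zeta)\big)B_0$$
again has zero diagonal. A dot denotes the derivative at $\zeta=0$.

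\begin{prop}\label{holo}
Let $r_0,\eps>0$. If $K$ is large enough, then for large $n$ the following holds with probability at least $1-\eps$.
For $|\zeta|<r_0$, the subspace $F_K(\zeta)$ is the graph of a map $\Theta(\zeta):F_K\to F_K^\perp$ that is holomorphic in $\zeta$, and
\begin{gather*}
\sup_{|\zeta|<r_0}\|\Theta(\zeta)-\zeta\dot\Theta\|_{\HS}\le\eps,\qquad\|\dot\Theta\|\le\eps,\qquad
\big|\|\dot\Theta\|_{\HS}^2-\varrho(z)\big|\le\eps,\\
\max_l|\tr(P_l\Pi_K)-Kp_l|\le\eps K.
\end{gather*}
In this disc, $\det X(\zeta)$ has the same zeros, with multiplicities, as the determinant of $\br(\zeta)^T(I+\Theta(\zeta)):F_K\to\C_0^K$.
\end{prop}
\begin{proof}
For a power series $f=\sum_mf_m\zeta^m$ with scalar, vector or matrix coefficients, put
$$|f|_*^2=\sum_m(1+m)^2r_0^{2m}\|f_m\|_{\HS}^2.$$
This is a Hilbert norm. It dominates a multiple of the supremum over the disc, and $|fg|_*\le C|f|_*|g|_*$.
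In this proof constants may depend on $r_0$.

Let $\Pi_k(\zeta)=\Pi_k+\Theta_k(\zeta)$ be the projection onto $F_k(\zeta)$ along $F_k^\perp$; its existence is part of the argument.
Then $\Theta=\Pi^\perp\Theta\Pi$. We write $Y=\dot\Theta$ and $\Theta_+=\Theta-\zeta Y$.

{\it The initial state.} By \eqref{V0}, $\Pi_n(\zeta)=V_0(\zeta)(V_0^*V_0(\zeta))^{-1}V_0^*$ is bounded and holomorphic for $|\zeta|\le c\sqrt n$.
It differs from $V(\zeta)V^*$ by an operator of bounded rank. Cauchy's estimates give
\begin{equation}\label{initial}
|\Theta_+|_*+\|Y^*Y\|_{\HS}=o(1),\qquad\|Y\|_{\HS}^2=n\sum_l\frac{|\dot p_l|^2}{p_l}+o(1)\le C_2
\end{equation}
at $k=n$. The series $\sigma_l(\zeta)=\tr(P_l\Pi_k(\zeta))-(k-1)p_l(\zeta)$ are also bounded at $k=n$.

Define $\Sigma$ using $|\sigma_l|_*$. Add to the events $\Good_k$ of Section~\ref{s:elim} the requirement that, at all times up to the current one,
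\begin{equation}\label{extra}
|\Theta_+|_*\le c_1,\qquad\|Y^*Y\|_{\HS}\le c_1,\qquad\|Y\|_{\HS}^2\le C_2+1,
\end{equation}
where $c_1$ is a small constant. We now consider one step on $\Good_k$.

{\it The recursion.} By \eqref{extra}, $|T^*\Theta T|_*$ is small. So at a regular step the series
$B(\zeta)=(Q(\zeta)-T^*\Pi(\zeta)T)^{-1}$ exists and is bounded; at an irregular step we set it equal to $B_0(\zeta)$.

Write the Schur complement of $Q(\zeta)-\Pi(\zeta)$ as $Q(\zeta)-\Pi'(\zeta)$.
If $y\in F_k(\zeta)$ and $\br(\zeta)^TT^*y=0$, then $\Pi'(\zeta)Ry=Ry$. If $y\in F_k^\perp$ and $QT^*y=0$, then $\Pi'(\zeta)Ry=0$.
The map $R$ is injective on both sets of vectors, because the pivot is invertible.
By counting dimensions, $\Pi'(\zeta)$ is the projection onto $F_{k-1}(\zeta)$ along $F_{k-1}^\perp$.

Put $N=Q(\zeta)-Q$, so that $|N|_*\le Cn^{-1/2}$, and let $\widetilde\Theta=\Theta-TNT^*$.
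The formula for the perturbation of a Schur complement reads
\begin{equation}\label{Theta step}
\Theta'=J^*\big(\widetilde\Theta+\widetilde\Theta\,TB(\zeta)T^*\widetilde\Theta\big)J.
\end{equation}
Set
$$\chi_l=|\Theta Te_l|_*+|e_l^*T^*\Theta|_*+k^{-1/2},\qquad\chi=\sum_l\chi_l.$$
The variable $\chi_l$ is bounded, depends only on $t_l$, and satisfies $\E\chi_l^2\le C/k$.

Define $E(\zeta)$ and $M_l(\zeta)$ as in Section~\ref{s:elim}, using $\Pi(\zeta)$ and $p_l(\zeta)$.
The $(l,m)$ entry of $E(\zeta)-E$ has norm at most $C\min(\chi_l,\chi_m)$, and $|M_l(\zeta)-M_l|_*\le C\chi$.
Off-diagonal entries remain centered. Hence \eqref{E moments}, \eqref{B expansion} and Lemma~\ref{one step}b) hold for these series, in the norm $|\cdot|_*$.
The proof of the second inequality of Lemma~\ref{drift} also applies: the coefficients in $\widehat\sigma_l$ change by $O(k^{-1/2})$,
and the rest of that proof is valid in a Hilbert space.
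As in \eqref{good}, the probability that the process is stopped before time $K$ for a reason other than \eqref{extra} is at most $CK^{-1/4}$.

{\it The two small quantities.} We show that $|\Theta_+|_*^2$ and $\|Y^*Y\|_{\HS}^2$ have negligible increments.
Since $\dot N=\bv\bv^*\dot NQ$, formula \eqref{JJ} gives
\begin{equation}\label{JJN}
JJ^*T\dot N=-\Pi^\perp TB\dot N,\qquad\dot NT^*JJ^*=\dot NBT^*\Pi.
\end{equation}
Put $\widetilde Y=Y-T\dot NT^*$. From \eqref{Theta step}, \eqref{JJ} and \eqref{JJN} we get $Y'=J^*\widetilde YJ$ and
\begin{align*}
\Theta_+'&=J^*(\Theta_++\Xi_1)J,&\Xi_1&=\widetilde\Theta\,TB(\zeta)T^*\widetilde\Theta-T(N-\zeta\dot N)T^*,\\
Y'^*Y'&=J^*(Y^*Y+\Xi_2)J,&\Xi_2&=-\widetilde Y^*\widehat B\widetilde Y-T\dot N^*\dot NT^*.
\end{align*}
Both $\Xi_1$ and $\Xi_2$ are negligible. Indeed, Lemma~\ref{one step}b) allows us to replace $B$ by $B_0$.
The result is bounded by $C\sum_{l\ne m}\chi_l\chi_m$, so its second moment is $O(k^{-2})$.
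Its mean is computed from $\E\,TMT^*=(k-1)^{-1}\sum_lM_{ll}P_l$.
The term not containing $N$ has mean zero, and the other terms have means of norm $O(k^{-3/2})$.

Let $M$ be $\Theta_+$ or $Y^*Y$, and let $\Xi$ be the corresponding error. By \eqref{JJ}, $|JJ^*MJJ^*-M|_*\le C\chi$. Therefore
$$|J^*(M+\Xi)J|_*^2-|J^*MJ|_*^2=2\,{\rm Re}\langle M,\Xi\rangle_*+O\big(\chi|\Xi|_*+|\Xi|_*^2\big),$$
which is negligible. Further, \eqref{JJ} gives, coefficient by coefficient and with $M_T=T^*MT$,
$$\|J^*MJ\|_{\HS}^2-\|M\|_{\HS}^2=\tr\widehat B(M^*M\mp MM^*)\mp\tr(BM_TBM_T^*),$$
where the upper signs refer to $\Theta_+$. We sum these identities with the weights of $|\cdot|_*$.
The first trace is negligible by Lemma~\ref{one step}c), since $\widehat B$ is paired with a matrix of bounded nuclear norm.

In the second trace we make three replacements, each at a negligible cost.
\begin{enumerate}
\item[(i)] Delete the off-diagonal entries of $M_T$. Their second moments are $O(k^{-2})$, and $|M_T|_*\le C\chi$.
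\item[(ii)] Replace $B$ by $B_0$, using Lemma~\ref{one step}b).
\item[(iii)] Replace the diagonal entries of $M_T$ by their means. These entries are independent,
and none of them is multiplied by its own conjugate, because $B_0$ has zero diagonal.
So the change is centered and has second moment $O(k^{-2})$.
\end{enumerate}
The means are $\tr(P_lM)/(k-1)=O(k^{-3/4})$, so what remains is negligible too.

{\it The norm of $Y$.} The same calculation, together with \eqref{JJN}, gives
\begin{align*}
\|Y'\|_{\HS}^2-\|Y\|_{\HS}^2={}&\tr\widehat B(Y^*Y-YY^*)-\tr\big(B(Y_T-\dot N)B(Y_T-\dot N)^*\big)\\
&+\tr B(\dot N\dot N^*-\dot N^*\dot N)+\|\dot N\|_{\HS}^2.
\end{align*}
Again the first trace is negligible, and we apply (i)--(iii) to the rest. Now $\E(Y_T)_{ll}=\dot p_l+O(k^{-3/4})$, with $\dot p_l=O(n^{-1/2})$.
So, up to a negligible error, we may put $B=B_0$ and $Y_T=\diag(\dot p_l)$.

Let $\alpha=\diag(\dot p_l/q_l)$. Then $\dot N=\bv\bv^*\alpha$ and $\diag(\dot p_l)-\dot N=B_0^{-1}\alpha$.
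It follows that the second trace equals $-\tr(B_0\dot N^*\dot N)$. As $\bv^*B_0\bv=-(d+1)$, the increment is, up to a negligible error,
$$(\bv^*B_0\bv+1)\|\dot N\|_{\HS}^2=-\sum_l\frac{|\dot p_l|^2}{q_l}.$$
By \eqref{p zeta},
$$n\sum_l|\dot p_l|^2\Big(\frac1{p_l}-\frac1{q_l}\Big)
=n\sum_l\overline{\dot p_l}\;\frac{d}{d\zeta}\log\big(p_l(\zeta)q_l(\zeta)\big)\Big|_{\zeta=0}
=\frac{\sqrt n\,\overline{\dot p_0}}{z_n}=\varrho(z_n).$$
Combine this with \eqref{initial}, and sum the negligible increments up to the stopping time.
If $K$ and then $n$ are large, with probability close to one the conditions \eqref{extra} are never violated,
and the estimates in the statement hold at time $K$.

{\it The zeros.} The operator $Q(\zeta)-\Pi_k(\zeta)$ acts on $F_k(\zeta)$ as $-\bv\,\br(\zeta)^T$.
It maps $F_k^\perp$ isomorphically onto $\ran Q(\zeta)$, since $F_k^\perp$ contains no non-zero vector of the form $\bv s$.
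So its determinant has the same zeros as that of $\br(\zeta)^T(I+\Theta_k(\zeta))$ on $F_k$.
These zeros do not depend on $k$, because the pivots are invertible throughout the disc.
For $k=n$ they are the zeros of $\det X(\zeta)$, since the constant vectors contribute only the factor $d-z_n(\zeta)\ne0$.
\end{proof}

The second ingredient concerns Gaussian matrices only.

\begin{lemma}\label{pencil}
Let $\Upsilon_m(\zeta)$ be non-random $\kappa m\times m$ matrices, holomorphic for $|\zeta|<r_0$, with Taylor coefficients over $\F$.
Assume that, as $m\to\infty$,
$$\sup_{|\zeta|<r_0}\|\Upsilon_m(\zeta)-\zeta\dot\Upsilon_m\|_{\HS}\to0,\qquad\|\dot\Upsilon_m\|\to0,\qquad\|\dot\Upsilon_m\|_{\HS}^2\to\varrho>0.$$
Let $G'$ be an $m\times\kappa m$ standard Gaussian matrix independent of $G_m$.
Then the zeros of $\det(G_m+G'\Upsilon_m(\zeta))$, multiplied by $\sqrt\varrho$, converge in distribution to the Ginibre process over $\F$
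in the disc of radius $\sqrt\varrho\,r_0$.
\end{lemma}
\begin{proof}
Write $G_m^{-1}=\sqrt m\,O_2\diag(\lambda_i)O_1$, where $\lambda=\lambda^{(m)}$, and $O_1,O_2$ are Haar unitary matrices, independent of each other and of $\lambda$.
Both $\det(G_m+G'\Upsilon_m(\zeta))/\det G_m$ and $\det(G_m-\sqrt\varrho\,\zeta)/\det G_m$ have the form
\begin{equation}\label{minors}
\sum_{I\subset[m]}\Big(\prod_{i\in I}\lambda_i\Big)\det\Xi(\zeta)_{I\times I},
\end{equation}
with $\Xi=\sqrt m\,O_1G'\Upsilon_mO_2$ and $\Xi=-\sqrt{\varrho m}\,\zeta O_1O_2$, respectively.

In both cases $\Xi$ is independent of $\lambda$, and each fixed corner of $\Xi$ converges to $\sqrt\varrho\,\zeta$ times a standard Gaussian matrix.
In the first case this holds because the corners of $m\,O_2^*\dot\Upsilon_m^*\dot\Upsilon_mO_2$ converge in probability to $\varrho I$,
while the non-linear part tends to zero in mean square. In the second case it is the classical limit theorem for entries of a Haar matrix.
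So the partial sums of \eqref{minors} over $I\subset[m_0]$ have a common limit for every $m_0$.

Given $\lambda$, the terms of \eqref{minors} are orthogonal, since the law of $\Xi$ is invariant under changes of sign of its rows.
For $|I|=s$, the Cauchy--Binet formula and invariance give, in both cases,
$$\E|\det\Xi_{I\times I}|^2\le(Cm)^s\binom ms^{-1}\le C_1^s\,s!.$$
By \eqref{Gauss tight} we may assume that $\lambda_i^2\le Mi^{-3/2}$. Since $\prod_{i\in I}i\ge s!$, we have
$$\sum_{|I|=s}\prod_{i\in I}i^{-3/2}\le(s!)^{-5/4}\Big(\sum_ii^{-5/4}\Big)^s.$$
So the conditional mean squares of the terms are dominated by a convergent series, uniformly in $m$ and $\zeta$.

Therefore the two functions have a common limit in distribution in $L^2$ of the disc, and hence for locally uniform convergence.
The limit equals $1$ at the origin, and Hurwitz's theorem completes the proof.
\end{proof}

\section{Local eigenvalue statistics --- proof of Theorem~B}\label{s:B}

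\begin{proof}[Proof of Theorem~B]
We condition on $\Omega_n$. Fix $r_0$, a small $\eps>0$ and a large $K$, and put $m=K-1$.
By Montel's theorem, we may pass to a subsequence along which the subspaces $F_K(\zeta)$ with rational $\zeta\in(-r_0,r_0)$,
the indicator of the event of Proposition~\ref{holo}, and the function $\Theta$ on that event all converge jointly in distribution.
We keep the same notation for the limits. The limiting event $\Good$ has probability at least $1-C\eps$.

{\it Rotation invariance.} For rational $\zeta$, the numbers $z_n(\zeta)$ are transcendental elements of $\F$, so Section~\ref{s:A} applies to them.
The coordinatewise ratios of $\bc(\zeta)$ to the vector $\bc$ built from $z_n(\zeta)$ tend to one.
Hence, in the limit, $\bS F_K(\zeta)$ is obtained from the corresponding subspace $\widehat F_K$
by intersecting with $(\bn\otimes{\bf 1})^\perp$ and projecting to $\F^\Sl\otimes\F_0^K$.
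This operation commutes with the unitary maps of $\F^\Sl\otimes\F_0^K$. By Proposition~\ref{Haar},
the joint law of the subspaces $\bS F_K(\zeta)$ is invariant under all these maps. From now on we work inside that space.

Choose uniformly random orthonormal bases $O$ of $\bS F_K$ and $O_\perp$ of its complement.
Then $(O,O_\perp)$ is a Haar unitary matrix, independent of the family $(O,O_\perp)^*\bS F_K(\zeta)$. Whenever it is possible, write
$$\bS F_K(\zeta)=\ran\big(O+O_\perp\Upsilon(\zeta)\big)$$
with $\Upsilon$ holomorphic in the disc; otherwise put $\Upsilon=0$. Then $\Upsilon$ is independent of $(O,O_\perp)$.

{\it The size of $\Upsilon$.} Let $a=O^*\bS^{-2}O$ and $b=O_\perp^*\bS^2O_\perp$; these matrices and their inverses are bounded by constants.
The columns of $\bS^{-1}Oa^{-1/2}$ and $\bS O_\perp b^{-1/2}$ are orthonormal bases of $F_K$ and $F_K^\perp$.
Expressing $\Theta$ in these bases, we get on $\Good$
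$$\Upsilon=b^{1/2}\Theta\,\big(a^{-1/2}+O^*\bS^2O_\perp b^{-1/2}\Theta\big)^{-1}.$$
The inverse exists because $\|\Theta\|\le C\eps$. Hence, on $\Good$, we have $\dot\Upsilon=b^{1/2}\dot\Theta a^{1/2}$ and
$$\sup_{|\zeta|<r_0}\|\Upsilon(\zeta)-\zeta\dot\Upsilon\|_{\HS}\le C\eps,\qquad\|\dot\Upsilon\|\le C\eps,\qquad\|\dot\Upsilon\|_{\HS}\le C.$$
Also $\|\dot\Theta\|_{\HS}^2=\tr(b^{-1}\dot\Upsilon a^{-1}\dot\Upsilon^*)$.
Given $\Upsilon$ and $F_K$, the matrices $a$ and $b$ are conjugated by independent Haar matrices. So this trace has conditional mean
$$\|\dot\Upsilon\|_{\HS}^2\;\frac{\tr a^{-1}}m\cdot\frac{\tr b^{-1}}{\kappa m}$$
and conditional variance $O(\|\dot\Upsilon\|_{\HS}^4/m)$. On $\Good$,
\begin{align*}
\tr a^{-1}&=\tr(\bS^2\Pi_K)=K\sum_{l\in\Sl}q_l+O(\eps K)=\kappa K+O(\eps K),\\
\tr b^{-1}&=\tr(\bS^{-2}\Pi_K^\perp)=K\sum_{l\in\Sl}p_l+O(\eps K)=K+O(\eps K).
\end{align*}
Therefore $\|\dot\Upsilon\|_{\HS}^2$ tends to $\varrho(z)$ in probability as $\eps\to0$ and $K\to\infty$.

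{\it The zeros.} On $\Good$, the determinant in Proposition~\ref{holo} converges, up to a non-vanishing holomorphic factor, to
$$\det\big(\bn^*O+\bn^*O_\perp\Upsilon(\zeta)\big).$$
The matrix $\bn^*(O,O_\perp)$ is distributed as $m$ rows of a Haar unitary matrix.
So it can be realized as an invertible matrix times a standard Gaussian matrix $(G_m,G')$, independently of $\Upsilon$.
The zeros of the last determinant are then those of $\det(G_m+G'\Upsilon(\zeta))$, which does not vanish at the origin.
By Hurwitz's theorem, outside an event of probability $C\eps$, the zeros of $\det X(\zeta)$ in the disc converge to these zeros.

The zeros of $\det X(\zeta)$ are the points $\sqrt n(\lambda-z_n)$, where $\lambda$ runs over the eigenvalues of $A$.
Let $\eps\to0$ and $K\to\infty$, and apply Lemma~\ref{pencil} conditionally on $\Upsilon$.
Since $r_0$ and the initial subsequence were arbitrary, the theorem follows.
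\end{proof}

\end{document}
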